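\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Ot}{\tilde O}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\slack}{\operatorname{slack}}
\newcommand{\own}{\operatorname{own}}
\newcommand{\inarc}{\operatorname{in}}
\newcommand{\outarc}{\operatorname{out}}

\title{Min $st$-Cut and Max $st$-Flow of an Undirected Planar Graph in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a min $st$-cut and a max $st$-flow of an undirected planar $n$-vertex graph with non-negative integer edge weights can be found deterministically in $O(n)$ time on the word RAM. The weights may be any integers that fit in a machine word. The best bound known before was $O(n\log\log n)$.
\end{abstract}

\section{Introduction}
Let $s$ and $t$ be vertices of an undirected graph with non-negative edge weights. A \emph{min $st$-cut} is a set of edges of least total weight whose removal separates $s$ from $t$. If the weights are read as capacities, its weight equals the value of a \emph{max $st$-flow}. In general graphs with $m$ edges and polynomially bounded integer weights, both can be found in $m^{1+o(1)}$ time~\cite{CKLPPS}.

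For planar graphs, Itai and Shiloach~\cite{IS} reduced the cut problem to shortest paths in the dual, and Reif~\cite{Reif} obtained $O(n\log^2n)$ time by divide and conquer. Hassin and Johnson~\cite{HJ} extended this to flows, and Frederickson~\cite{Fre87} lowered the bound to $O(n\log n)$. Wulff-Nilsen~\cite{WN} then found a min $st$-cut in $O(n\log\log n)$ time and asked whether linear time is possible. Italiano, Nussbaum, Sankowski, and Wulff-Nilsen~\cite{INSW} gave this bound for both problems. Eisenstat and Klein~\cite{EK} achieved linear time for integer weights that sum to $O(n)$. Gholami and Hajiaghayi~\cite{GH} recently gave a linear time algorithm for global min cut, where the vertices to be separated are not prescribed.

We answer the question of~\cite{WN} for integer weights. Our model is the word RAM with word size $w\geq\log n$ and with addition, multiplication, shifts, and Boolean operations, as in Thorup's linear time shortest path algorithm~\cite{Thorup}.

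\begin{theorem}\label{Thm:Main}
In an undirected planar $n$-vertex graph with non-negative $O(w)$-bit integer weights, a min $st$-cut and a max $st$-flow can be found deterministically in $O(n)$ time.
\end{theorem}

Unlike the algorithms of~\cite{WN,INSW}, ours does not apply to real weights that can only be added and compared. We derive Theorem~\ref{Thm:Main} from a result on distances.

\begin{theorem}\label{Thm:Pairs}
Let a plane acyclic digraph of size $n$ have non-negative $O(w)$-bit integer edge lengths. Let $s_1,\ldots,s_k,t_k,\ldots,t_1$ occur in this order on its external face, repetitions allowed, and let each $s_i$ reach $t_i$. Then all distances $d(s_i,t_i)$ can be found deterministically in $O(n+k)$ time.
\end{theorem}

The algorithm of~\cite{WN} spends $O(n\log\log n)$ time computing all boundary-to-boundary distances in pieces of polylogarithmic size. We compute most of these distances only approximately, many to a word, and round them so that the Monge property still holds exactly. The error is small compared with the reduced length under a given potential. Solving the rounded problem therefore gives a much better potential, and after a few rounds the answer is exact. Starting from scratch in each round would cancel the gain from packing. The key point is that most approximations can be prepared once, before any potential is known: every potential spoils only a small fraction of them.

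Several ingredients come from earlier work. The split into a coarse and a fine phase is from~\cite{WN,INSW}, and the use of Monge matrices for boundary distances is due to Fakcharoenphol and Rao~\cite{FR}. Lemmas~\ref{Lem:Acyclic} and~\ref{Lem:Rotate} are versions of the monotonicity properties behind Klein's multiple-source shortest path algorithm~\cite{Klein}. Divisions with exponentially separated piece sizes appear in Henzinger et al.~\cite{HKRS}, and improving a potential in rounds is the idea of scaling~\cite{Gabow}.

Section~\ref{sec:Prelim} contains definitions and tools, and Section~\ref{sec:Reif} reduces Theorem~\ref{Thm:Main} to Theorem~\ref{Thm:Pairs}. Section~\ref{sec:Routes} describes the perturbed distance matrices we work with. The algorithm is given in Section~\ref{sec:Algo}. Its main data structure is built in Sections~\ref{sec:Refresh} and~\ref{sec:Sketch}, and the division of the graph that it uses is built in Section~\ref{sec:Div}. Section~\ref{sec:Concl} lists open problems.

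\section{Preliminaries}\label{sec:Prelim}
\paragraph{Pieces}
A \emph{piece} of a connected plane graph is a vertex set inducing a connected subgraph, ignoring edge directions. Its \emph{boundary edges} are the edges with exactly one end in it. Its \emph{holes} are the faces of the induced subgraph that contain boundary edges. The following is proved in Section~\ref{sec:Div}.

\begin{theorem}\label{Thm:Div}
Given a connected plane $n$-vertex graph of maximum degree three, we can find in $O(n)$ time nested partitions into pieces, one for each \emph{size} $\rho=(2/3)^jn$ above a fixed constant. Each piece of size $\rho$ has at most $\rho$ vertices, at most two holes, and $O(\sqrt\rho\log^8\rho)$ boundary edges. Together these pieces have $O((n/\sqrt\rho)\log^8\rho)$ boundary edges.
\end{theorem}

The \emph{children} of a piece are the pieces of the next smaller size inside it. A piece is represented by its children and the order of its boundary edges along its holes.

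\paragraph{Monge matrices}
A $p\times q$ matrix $A$ with entries in $\mathbb Z\cup\{\infty\}$ is \emph{Monge} if
\[
A(i,j)+A(i',j')\leq A(i,j')+A(i',j)\qquad(i<i',\ j<j').
\]
We always delete rows and columns without finite entries. The inequality then implies that if $A(i,j')$ and $A(i',j)$ are finite, with $i\leq i'$ and $j\leq j'$, then all of $[i,i']\times[j,j']$ is finite. In particular, the finite entries of a row or column form an interval.

A \emph{product} with $A$ takes offsets $o(i)$ and returns $\min_i(o(i)+A(i,j))$ for all $j$, or does the same for the transpose. For a large integer $M$, the \emph{completion}
\[
\bar A(i,j)=\min_{i',j'}\bigl(M|i-i'|+A(i',j')+M|j'-j|\bigr)
\]
is a finite Monge matrix that agrees with the finite entries of $A$. A product with $\bar A$ costs one product with $A$ and $O(p+q)$ time.

Suppose $A$ is finite. For $i<i'$, the difference $A(i',j)-A(i,j)$ is non-increasing in $j$. This gives the \emph{tie rule}. Take rows $i_1\leq\cdots\leq i_m$ and columns $1=j_0\leq\cdots\leq j_m=q$. Choose offsets such that rows $i_a$ and $i_{a+1}$ tie in column $j_a$, and give other rows offset $\infty$. Then row $i_a$ attains the minimum in all columns of $[j_{a-1},j_a]$.

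A \emph{box} is a submatrix $[i_0,i_1]\times[j_0,j_1]$. Its \emph{border} consists of its first and last rows and columns. A \emph{chain} is a sequence of entries that is non-decreasing in both coordinates.

\begin{Lem}\label{Lem:Chain}
Consider a sequence of boxes of $\bar A$ with known corner entries and at most $h$ rows each, where the last entry of each box is the first entry of the next. Any chain in their union can be evaluated with $O(\log h)$ products and $O((p+q)\log h)$ further time. In particular, any chain of $A$ can be evaluated with $O(\log(p+q))$ products.
\end{Lem}
\begin{proof}
Choose in each box a row whose first and last entries in the box are known. By the tie rule, one product reveals all chosen rows within their boxes. The same holds for columns. In this way we reveal all borders, then the middle row of each box, and then a column that separates the chain entries above the middle row from those below it. A box with more than two rows is replaced by its upper left and lower right parts, whose corners are now known. We repeat this $O(\log h)$ times.
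\end{proof}

\paragraph{Mass and bad boxes}
The \emph{mass} of a finite box is
\[
A(i_0,j_1)+A(i_1,j_0)-A(i_0,j_0)-A(i_1,j_1).
\]
It is non-negative, and additive when the box is split along a row or column. The \emph{$z$-grid} splits $A$ into boxes along every $z$th row and column, so that neighbouring boxes share a side. A box is \emph{mixed} if it has both finite and infinite entries.

Under a potential $y$, the \emph{slack} of an arc, path, or matrix entry from $u$ to $v$ is its length plus $y(u)-y(v)$. The potential is \emph{feasible} if no slack is negative, and \emph{tight} means of slack zero. For a feasible $y$, the two \emph{margins} of a finite box are the minima, over its entries, of
\[
\slack(i,j)-\mass([i,i_1]\times[j_0,j])\quad\text{and}\quad\slack(i,j)-\mass([i_0,i]\times[j,j_1]).
\]
In both expressions $A(i,j)$ cancels, leaving a row term plus a column term. So the margins can be computed from the border, in time linear in its size. Fix $\Lambda\geq4$. A finite box of mass $\mu>0$ is \emph{bad} for $y$ if both margins are less than $\mu/\Lambda$. In a finite box that is not bad, every slack is at least $\mu/\Lambda$.

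\begin{Lem}\label{Lem:Bad}
Let the finite entries have $O(w)$ bits and let $S=1+w/\log\Lambda$. For any feasible potential, the $z$-grid has $O(S(1+(p+q)/z))$ bad or mixed boxes. Their entries can be partitioned into $O(Sz)$ chains in near-linear time.
\end{Lem}
\begin{proof}
Call a sequence of boxes an antichain if each lies above and to the right of the next. An antichain has at most two mixed boxes, since a box between two of them is finite.

Let $X,Z,Y$ be an antichain of bad boxes, and let $(i,j)\in X$ and $(i',j')\in Y$. Then
\[
\slack(i,j)+\slack(i',j')=\slack(i,j')+\slack(i',j)+\mass([i,i']\times[j',j]).
\]
The last box contains $Z$, the box in the first margin of $X$, and the box in the second margin of $Y$, and these three do not overlap. Hence those two margins sum to at least $\mass Z$, and $\mass X+\mass Y>\Lambda\mass Z$. Moving away from the lightest box of an antichain of bad boxes, each step after the first thus multiplies the mass by at least $\Lambda-1$. So such an antichain has $O(S)$ boxes.

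The first claim follows because each antidiagonal of the grid is an antichain. For the second, take a sequence of entries of these boxes with increasing rows and decreasing columns. The boxes of every $2z$th entry form an antichain, so the sequence has length $O(Sz)$. The greedy partition into chains uses no more chains than the length of the longest such sequence.
\end{proof}

\section{From Reif's Reduction to Acyclic Graphs}\label{sec:Reif}
We may assume that the input graph is connected. Find a shortest path $P=p_1\cdots p_k$ in the dual from face $s$ to face $t$, and cut the dual open along $P$. This gives a graph $D$ with $p_1,\ldots,p_k$ and their copies $p_k',\ldots,p_1'$ on the external face. The weight of a min $st$-cut is $\nu=\min_id_D(p_i,p_i')$, and a path attaining it gives the cut~\cite{IS,Reif}. Each shortest path tree in this section takes linear time by Thorup's algorithm for undirected graphs~\cite{Thorup}.

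\begin{Lem}\label{Lem:Acyclic}
In linear time we can build a plane acyclic digraph with $s_1,\ldots,s_k,t_k,\ldots,t_1$ on its external face such that $d(s_i,t_j)=d_D(p_i,p_j')$ for all $i$ and $j$.
\end{Lem}
\begin{proof}
In the external face, attach a leaf $s_i$ to each $p_i$, a leaf $t_i$ to each $p_i'$, and a leaf $o$ to $p_1$, by edges of length zero. Do this so that $o,s_1,\ldots,s_k,t_k,\ldots,t_1$ is the clockwise order. Let $T$ be a shortest path tree of $D+o$ rooted at $o$, and walk clockwise around $T$ from $o$.

The walk meets each end of a non-tree edge once and each end of a tree edge twice. Create a vertex for each such meeting. Join the meetings at each vertex of $D$, in the order of the walk, by a directed path of length zero. Replace each tree edge by its two sides, directed along the walk. Direct each non-tree edge of $D$ from its earlier to its later end. Make the $s_i$ sources and the $t_j$ sinks. The result is plane and acyclic, and its paths project to walks in $D$ of equal length.

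Conversely, let $W$ be a shortest path from $s_i$ to $t_j$ in the undirected graph, chosen with the fewest non-tree edges. If one vertex of $W$ is an ancestor of another, then $W$ follows $T$ between them. We use the fact that three paths from a vertex to $o$, $s_i$, and $t_j$ that are otherwise disjoint leave that vertex in this clockwise order.

Let $v$ be an inner vertex of $W$. If $W$ uses the parent edge of $v$, it enters at the first meeting at $v$ or leaves at the last. Otherwise, apply the fact to the tree path from $v$ to $o$ and the two halves of $W$. In both cases $W$ enters $v$ at an earlier meeting than it leaves.

Let $W$ traverse a non-tree edge of $D$ from $u$ to $v$, and let $z$ be their lowest common ancestor. No ancestor of $z$, including $z$, is on $W$. Apply the fact at $z$ to the tree path to $o$, the path that descends towards $u$ until it meets $W$ and follows $W$ back to $s_i$, and the corresponding path towards $v$ and $t_j$. It shows that the walk reaches $u$ before $v$. Hence $W$ is the projection of a directed path.
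\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main} from Theorem~\ref{Thm:Pairs}]
We obtain all $d_D(p_i,p_i')$ and $d_D(p_i,p_{i+1}')$ in linear time, and with them $\nu$ and a min $st$-cut. It remains to find a flow of value $\nu$, where we may assume $\nu>0$.

The matrix $d_D(p_i,p_j')$ is Monge. By the tie rule we can find positive offsets $o_i$ such that $i=j$ minimizes $o_i+d_D(p_i,p_j')$ for every $j$. Add to $D$ edges $p_ip_i'$ of length $\nu$, and a root joined to each $p_i$ by an edge of length $o_i$. Let $y$ be the distances from the root. Clearly $y(p_j')\leq y(p_j)+\nu$.

We prove equality by induction on the depth of $p_j'$ in the shortest path tree. If the path to $p_j'$ uses no edge $p_ip_i'$, then $y(p_j')\geq o_j+\nu\geq y(p_j)+\nu$. Otherwise let $p_ip_i'$ be the last such edge. By induction it is not traversed from $p_i'$ to $p_i$. As $P$ is a shortest path,
\[
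y(p_j')=y(p_i)+\nu+d_D(p_i',p_j')\geq y(p_j)+\nu.
\]
As in~\cite{HJ}, send through each primal edge the difference of $y$ across its dual edge. The two copies of an edge of $P$ give the same value, and no capacity is exceeded. The differences sum to zero around every dual face except $s$ and $t$, where they sum to $\pm\nu$. This is a max $st$-flow.
\end{proof}

\paragraph{Normal form}
We now turn to Theorem~\ref{Thm:Pairs}. Let $M$ exceed the total edge length. Add paths $a_0\to a_1\to\cdots\to a_k$ and $b_k\to\cdots\to b_1\to b_0$ with edges of length $M$, and add edges $a_is_i$ and $t_ib_i$ of length zero. Delete all vertices that are on no path from $a_0$ to $b_0$. The graph now has one source and one sink, both on the external face. In such a graph the incoming edges of each vertex are consecutive, so we can split vertices until all degrees are at most three. Such a graph also has a drawing, with the given embedding, in which all edges point upward~\cite{DT}. Call the result $G$ and let $n$ be its size.

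Put $\alpha_i=a_{i-1}a_i$ and $\omega_i=b_ib_{i-1}$. Our paths will start and end at edges, and the length of a path counts its last edge but not its first. The distance from $\alpha_i$ to $\omega_j$ is always finite, and for $i=j$ it equals $d(s_i,t_i)+M$.

\section{Distance Matrices of Pieces}\label{sec:Routes}
Apply Theorem~\ref{Thm:Div} to $G$. In this section pieces have size at most $r'$, and $\Ot$ hides factors $(\log r')^{O(1)}$.

\subsection{Routes}
Thicken the subgraph induced by a piece and fill all faces that are not holes. The result is a disk or an annulus. A \emph{route} of the piece is a homotopy class, in this surface, of directed paths from an entering boundary edge to a leaving one. In the universal cover, a lift of a route is just a pair of boundary points.

If two lifted routes $(a,b)$ and $(c,d)$ interleave along the boundary, their paths share a vertex, so $(a,d)$ and $(c,b)$ are lifted routes too. An assignment $\ell$ of non-negative integers to the routes is \emph{consistent} if in this situation
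\begin{equation}\label{eq:Cons}
\ell(a,d)+\ell(c,b)\leq\ell(a,b)+\ell(c,d).
\end{equation}
Shortest path lengths in $G$ are consistent.

The \emph{route graph} of a set of disjoint pieces has their boundary edges as vertices and their routes as arcs. It is acyclic because $G$ is. For the proofs, give each disk or annulus a hyperbolic metric with strictly convex boundary and draw routes as geodesics. Two lifted routes then cross exactly when they interleave.

If the drawings of two paths meet, they share a vertex or have crossing arcs. By~(\ref{eq:Cons}) we can then \emph{swap} their remaining parts without increasing the total length. Every path is drawn as a simple curve. Indeed, a route does not cross itself because it is the class of a simple path, and swapping at two crossing arcs of one path would create a directed cycle.

Let a piece $X$ be partitioned into smaller pieces with consistent lengths. The \emph{induced} length of a route of $X$ is the least length of a path of that class in their route graph. Swapping shows that induced lengths are consistent.

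\subsection{Panels}
In an annulus, fix a cut from one hole to the other. The \emph{winding} of a route is the signed number of times it crosses the cut. List the boundary edges of each hole starting from the cut. In a disk, all windings are zero and the list starts anywhere.

\begin{Lem}\label{Lem:Wind}
The windings of all routes from a given hole to a given hole differ by at most five.
\end{Lem}
\begin{proof}
In the upward drawing of $G$, two directed paths with the same ends form a closed curve that winds at most once around any point. So two routes with the same ends have windings that differ by at most two. A route from a hole to itself has winding $-1$, $0$, or $1$, since it is simple. For different holes, suppose the windings of routes $(a,b)$ and $(c,d)$ differ by six or more. Then a lift of the first interleaves with four consecutive lifts of the second. This gives four routes from $a$ to $d$, a contradiction.
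\end{proof}

We arrange the routes of a piece in matrices called \emph{panels}. There is one panel for each ordered pair of holes and each winding that occurs, except for routes of winding zero from a hole to itself. For those we halve the list of the hole recursively, as in~\cite{FR}. Each interval of this recursion gets two panels, for the routes from either half to the other.

In the universal cover, the rows and the columns of a panel occupy disjoint boundary intervals. Number both from left to right, as seen when travelling from rows to columns, and give missing routes length $\infty$. By~(\ref{eq:Cons}), panels are Monge. Each boundary edge belongs to $\Ot(1)$ panels.

\begin{Lem}\label{Lem:Modify}
Consistency is preserved if a finite box of a panel is replaced by a finite non-negative Monge matrix with the same border.
\end{Lem}
\begin{proof}
We change the lifts of the box one at a time. Consider an instance of~(\ref{eq:Cons}) that involves an interior entry of the lift being changed. There are disjoint boundary intervals from $a$ to $c$ and from $b$ to $d$. Subdivide the first at the box's first and last rows, where these lie in it, and subdivide the second likewise at columns.

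Every resulting pair of a row and a column is a lifted route. To see this, note that a new row has a route to the column of the interior entry. This route interleaves with a route from $a$ or $c$ to the other of $b,d$, so the new row has routes to both $b$ and $d$. New columns are symmetric, and a new row and a new column meet inside the box.

Inequality~(\ref{eq:Cons}) is the sum of the inequalities for adjacent rows and adjacent columns of the subdivision. Each of these either lies within the box or involves no interior entry, so each still holds.
\end{proof}

\subsection{Sweeps}
A \emph{sweep} computes shortest path distances, forward or backward and from arbitrary initial labels, in an induced subgraph of a route graph. We assume constant time access to panel entries and to the finite interval of each row and column.

A sweep takes $\Ot(1)$ time per vertex. Process the vertices in topological order. When the label $y(i)$ of a row is final, insert the function $j\mapsto y(i)+A(i,j)$ into a lower envelope structure for its panel $A$. The label of a column is found by querying its panels. The difference of two such functions is monotone, so the following standard structure suffices. In a lazily built binary tree on the columns, store a function at the $O(\log r')$ nodes that make up its domain. A node keeps the function that is best at its midpoint and passes the other to the only child where it can still win. Ties can be broken lexicographically.

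If every vertex is given a sufficiently large initial label by default, a sweep returns a feasible potential that is finite everywhere.

Again let $X$ be partitioned into smaller pieces. If $X$ is an annulus, lift their route graph to the $13$-fold cyclic cover of $X$. We call the result, or the route graph itself if $X$ is a disk, the \emph{cover graph}. Each panel of a smaller piece has $O(1)$ copies in it, so sweeps work as before. By Lemma~\ref{Lem:Wind}, the cover separates the windings and determines their order. The cut of $X$ and the lifts are read off the plane graph in which each disk child is a vertex and each annular child is a vertex with a loop. Lifts for deeper descendants are obtained by composition.

For a panel $A$ of $X$, place its rows in sheet zero and its columns in the sheet given by its winding. Let $H_A$ be the union of all paths in the cover graph from these rows to these columns. All such paths have the same winding, so $H_A$ lifts isomorphically to the universal cover. A product with the induced matrix $A$ is one sweep of $H_A$.

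\begin{Lem}\label{Lem:Local}
Each vertex of the cover graph lies in $\Ot(1)$ graphs $H_A$, and all these graphs can be found in $\Ot(1)$ time per vertex.
\end{Lem}
\begin{proof}
Only the panels from the recursive halving need an argument. Fix a hole and a vertex $v$. Among the boundary edges of this hole in sheet zero, find the first and last that reach $v$ and the first and last that are reached from $v$. Four sweeps do this for all $v$.

Let $v$ lie on a path with both ends in an interval $I$. Then $I$ contains one of these four edges. Otherwise, edges of both kinds occur before $I$, in $I$, and after $I$, so two edges that reach $v$ interleave with two edges reached from $v$. A path into $v$ then meets a path out of $v$ at a point other than $v$, which creates a directed cycle.

So $v$ is a candidate for at most four intervals at each depth. Two reachability sweeps among the candidates give each $H_A$.
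\end{proof}

Sweeps with all lengths set to zero also give the finite interval of every row and column.

\section{The $O(n)$ Time Algorithm}\label{sec:Algo}
\paragraph{Parameters}
The algorithm is recursive over a sequence of sizes that we call \emph{scales}. For a scale $r'$, let $\lambda$ be a power of two in $\Theta(\log^\gamma r')$, where $\gamma$ is a constant. The next smaller scale is a size $r=\Theta(\lambda^{100})$. Starting from $n$, this defines scales $r_0<r_1<\cdots<r_L<n$. We stop at the first scale $r_0$ below a sufficiently large constant. Let $\lambda_i$ be the value of $\lambda$ that defines $r_i$.

For consecutive scales $r<r'\leq r_L$, put
\[
\beta=\lambda^2,\qquad Q=\lambda^{12},\qquad\Lambda=2^{\lceil w/\lambda^5\rceil}.
\]
Then $S=O(\lambda^5)$ in Lemma~\ref{Lem:Bad}. Since $r'$ is at most polylogarithmic in $n$, we may assume $\Lambda\geq(r')^2$. The exponents hidden by $\Ot$ will not depend on $\gamma$, and we choose $\gamma$ so that all hidden factors are at most $\lambda$.

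\paragraph{Sketches and instances}
A \emph{block} is a box of the $\beta$-grid of a panel. A \emph{packed matrix} has at most $(\beta+1)\times(\beta+1)$ fields of $O(\log\Lambda)$ bits, and so fits in $O(1)$ words. We use standard word parallelism (see~\cite{FW,AH}). Fieldwise addition, subtraction, minimum, shifts, and multiplication by a common scalar take $O(1)$ time. By repeated doubling, $O(\log\beta)$ time suffices to replicate a row or column, or to take minima or prefix sums along rows or columns. Changing the field width takes $O(\beta\log\beta)$ time.

For a finite block of mass $\mu>0$, let $m(i,j)=\mass([i_0,i]\times[j_0,j])$. Let $\theta$ be the power of two, possibly less than one, with $\mu/2<\Lambda^6\theta\leq\mu$. A \emph{sketch} of the block is a packed matrix giving every $m(i,j)$ in units of $\theta$ with error at most $\Lambda\theta$.

An \emph{instance} at scale $r$ consists of consistent lengths for all pieces of size $r$, accessible in constant time, and sketches of all finite blocks of positive mass. No sketches are needed at scale $r_L$. The next lemma is proved in Section~\ref{sec:Refresh}.

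\begin{Lem}\label{Lem:Refresh}
Consider an instance at scale $r$, and let $\ell$ be the lengths it induces at scale $r'$. After $O(n/\lambda)$ preprocessing time, the following \emph{refresh} takes $O(n/\lambda^6)$ time. Given a feasible integer potential $x$ for the instance, it produces an instance at scale $r'$ whose lengths $\ell'$ satisfy, for every route $e$,
\begin{equation}\label{eq:Refresh}
\ell(e)\leq\ell'(e)\leq\ell(e)+\slack_x(e)/\Lambda,
\end{equation}
where the slack is taken with respect to $\ell$.
\end{Lem}

\paragraph{The recursive problem}
An instance at scale $r$ defines a matrix of distances from those $\alpha_p$ to those $\omega_q$ that are boundary edges. This matrix is finite. It is Monge by swapping, since all these edges lie on the external face. The problem at scale $r$ is to evaluate a given chain of entries $(p,q)$ with $|p-q|\leq11r$.

At scale $r_L$ we apply Lemma~\ref{Lem:Chain} directly. Its $O(\log n)$ sweeps take $O(n/\lambda_L)$ time. At a smaller scale $r$, with next scale $r'$, we use two phases.

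\subsection{First phase}
Among any $r'$ consecutive edges $\alpha_p$, one is a boundary edge at scale $r'$, and the same holds for the $\omega_q$. For $h\in\{0,5r'\}$ and each $a$, choose such indices $p_a$ and $q_a$ in $[h+10ar',h+10ar'+r')$. The first phase finds the exact corner entries of the boxes $[p_a,p_{a+1}]\times[q_a,q_{a+1}]$. For each $h$, these corners form two chains: the staircase $(p_a,q_a),(p_a,q_{a+1}),(p_{a+1},q_{a+1}),\ldots$ and the one through the entries $(p_{a+1},q_a)$. We treat the four staircases separately.

We maintain a potential $x$ at scale $r'$ that is feasible for $\ell$, starting with $x=0$. A round consists of the following steps.
\begin{enumerate}
\item Extend $x$ to a feasible potential at scale $r$, by a sweep inside each piece from its entering edges. Perform a refresh to obtain $\ell'$.
\item Evaluate the staircase under $\ell'$ by a recursive call.
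\item By the tie rule and one sweep, find a potential $x'$ that is feasible for $\ell'$ and makes all entries of the staircase tight.
\item Replace $x$ by $\lfloor(1-1/\Lambda)x'+x/\Lambda\rfloor$.
\end{enumerate}

We measure all slacks with respect to $\ell$. By~(\ref{eq:Refresh}), every route has $\slack_{x'}\geq-\slack_x/\Lambda$. So the convex combination in step 4 is feasible, and it stays feasible when rounded down because lengths are integers.

Since $\ell\leq\ell'$, a staircase entry has $\slack_{x'}\leq0$. Its new slack is therefore less than $1+\slack_x/\Lambda$. After $O(\lambda^5)$ rounds, all staircase entries have slack at most two. Summing~(\ref{eq:Refresh}) along a shortest path shows that the values found in the next round exceed the true ones by at most $2/\Lambda$. They are integers, so they are exact.

\subsection{Second phase}
The requested entries have $|p-q|\leq11r\leq r'$. So each lies in one of the boxes above, for one of the two values of $h$, unless its indices are within $O(r')$ of $1$ or $k$. Two more boxes cover these exceptions, and their corners are found with $O(1)$ sweeps. Every box has $O(r')$ rows. Lemma~\ref{Lem:Chain} thus evaluates all requested entries with $O(\log r')$ sweeps at scale $r$, in $\Ot(n/\sqrt r)$ time.

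\subsection{Running time}
Let $T_i$ be the time for the problem at scale $r_i$. A round takes $O(n/\lambda_i^6)+T_{i+1}$ time, so
\[
T_i=O(n/\lambda_i)+O(\lambda_i^5)\,T_{i+1}.
\]
Here $\lambda_{i+1}=\Theta(r_{i+1}^{1/100})$ grows faster than any power of $\lambda_i=\Theta(\log^\gamma r_{i+1})$. Hence $T_i=O(n/\lambda_i)$ by induction.

The pieces at scale $r_0$ have constant size, so their true lengths and sketches can be computed by brute force in $O(n)$ time. We apply the two phases once more, with single vertices as the smaller pieces and $r'=r_0$. The first phase is now four calls at scale $r_0$, and the second is $O(1)$ sweeps of $G$. This gives all distances from $\alpha_i$ to $\omega_i$ in $O(n)$ time.

Finally, all numbers have $O(w)$ bits. Suppose paths have length at most $U$ under $\ell$, and $|x|=O(U)$. By~(\ref{eq:Refresh}), paths have length at most $2U$ under $\ell'$. Each row of the staircase attains the minimum in some column, so the offsets in step 3 differ by at most $2U$, and we can keep $|x'|\leq4U$. Thus $U$ at most doubles per scale, and there are $O(\log^*n)$ scales. This proves Theorem~\ref{Thm:Pairs}.

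\section{Refreshing}\label{sec:Refresh}
We now prove Lemma~\ref{Lem:Refresh}. Consider the forest of pieces of sizes between $r$ and $r'$. It has depth $O(\log r')$, and its \emph{leaves} are the pieces of size $r$. We call the lengths $\ell$ induced by the leaves \emph{true}.

For a piece of size $\rho$, let $\kappa$ be a power of two in $\Theta(\sqrt\rho/Q)$. It is a multiple of $\beta$. A panel is \emph{small} if it has at most $\kappa$ rows and at most $\kappa$ columns. A \emph{cell} is a box of the $\kappa$-grid of a panel that is not small. A piece has $\Ot(Q^2)$ cells.

By Lemma~\ref{Lem:Local}, performing $z$ products with every panel of every piece of size $\rho$ takes $\Ot(zn/\sqrt\rho)$ time if we sweep over the children. It takes $\Ot(zn/\sqrt r)$ time if we sweep over the leaves.

\subsection{Rounding a block}
\begin{Lem}\label{Lem:Round}
From the border and a sketch of a finite block $A$ of mass $\mu$, we can build in $\Ot(\beta)$ time an integer Monge matrix $A'$ with the same border and $A\leq A'\leq A+\mu/\Lambda^4$. It is the minimum of two matrices of the form $f(i)+g(j)-\sigma N(i,j)$, where $\sigma$ is a power of two and $N$ is a packed matrix with entries in $[0,\Lambda^5]$.
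\end{Lem}
\begin{proof}
If $\mu=0$, then $A$ has this form with $N=0$. Otherwise, the sketch gives the mass of each $2\times2$ box up to an error of $4\Lambda\theta$. Let $\sigma=\max\{1,16\Lambda\theta\}$. If $\sigma=1$, rounding to the nearest integer gives these masses exactly. If not, round each estimate down to a multiple of $\sigma$, subtract $\sigma$, and replace negative values by zero. In both cases we get non-negative multiples of $\sigma$ that fall short of the masses by at most $3\sigma$. Let $\sigma N$ be their two-dimensional prefix sums.

The remainder $R=m-\sigma N$ consists of the prefix sums of non-negative numbers. Their total $R^*$ is at most $48\beta^2\Lambda\theta\leq\mu/\Lambda^4$. The last row and column of $R$ can be computed from the border. Define
\[
R'(i,j)=\max\{0,\ R(i,j_1)+R(i_1,j)-R^*\}
\]
and $A'(i,j)=A(i_0,j)+A(i,j_0)-A(i_0,j_0)-\sigma N(i,j)-R'(i,j)$. We have $0\leq R'\leq R\leq R^*$, and $R'=R$ on the border. Also $-R'$ is Monge, since $R'$ is a convex function of the sum of a non-decreasing row term and a non-decreasing column term.
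\end{proof}

\subsection{Preprocessing}
We compute \emph{stored} lengths $\hat\ell\geq\ell$ for all pieces of the forest. They will be consistent. On every finite cell of true mass $\mu$ in a non-leaf piece, they will satisfy
\begin{equation}\label{eq:Stored}
\hat\ell\leq\ell+\mu/\Lambda^2,\quad\text{with }\hat\ell=\ell\text{ on the border.}
\end{equation}

\paragraph{Reference potentials}
For each such cell $[i_0,i_1]\times[j_0,j_1]$ of a true panel $A$, compute its border by sweeps over the leaves. Then sweep the cover graph over the leaves from the rows of the cell, once with offsets $-A(i,j_1)$ and once with offsets $-A(i,j_0)$. This gives two feasible \emph{reference potentials}.

Under the first, an entry $(i,j)$ of the cell has slack $\mass([i_0,i]\times[j,j_1])$. This is at most $\mu$, and it is zero in the first row and last column. The second potential makes the other two sides tight.

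All this takes $\Ot(Q^2n/\sqrt r)$ time. Each panel inherits $\Ot(Q^2)$ feasible potentials: one for each of its copies under each reference potential of its own piece or of an ancestor.

\paragraph{Protected blocks}
We process the pieces bottom-up. Start from the lengths induced by the stored lengths of the children, or from the true lengths in a leaf. Compute the borders of all blocks, using $\Ot(\sqrt\rho/\beta)$ products per panel or direct access in a leaf. This takes $\Ot(n/\beta)$ time in total.

For each panel and each inherited potential, descend through the $2^a\beta$-grids, from the whole panel down to blocks. Subdivide only boxes that are bad or mixed. The bad or mixed blocks that we reach are \emph{protected}. By Lemma~\ref{Lem:Bad}, these searches take $\Ot(Q^2Sn/\sqrt r)$ time, and the protected entries of a panel form $\Ot(Q^2S\beta)$ chains. We compute these entries by Lemma~\ref{Lem:Chain}, or by direct access in a leaf, and store them explicitly. Both their number and the time taken are $\Ot(Q^2S\beta n/\sqrt r)=\Ot(n/\lambda^{19})$.

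\paragraph{Rounded blocks}
All other finite blocks are replaced according to Lemma~\ref{Lem:Round}. Sketches for the leaves are part of the instance. For the other pieces we use the next lemma, which is proved in Section~\ref{sec:Sketch}.

\begin{Lem}\label{Lem:Sketch}
Let the children of a piece of size $\rho$ have $K$ boundary edges and $K'$ explicitly stored routes in total. For the lengths induced by their stored lengths, sketches of all finite blocks of positive mass can be computed in $\Ot(K\sqrt\rho/\beta+K')$ time.
\end{Lem}

The total time so far is $\Ot(n/\beta)=O(n/\lambda)$. The stored lengths are consistent by Lemma~\ref{Lem:Modify}, and they can be accessed in constant time.

To prove~(\ref{eq:Stored}), fix a reference potential. Each copy of a rounded block of mass $\mu'$ lies in a finite box that is not bad, so its slacks before rounding are at least $\mu'/\Lambda$. Rounding therefore multiplies each slack by at most $1+\Lambda^{-3}$. Slacks add along paths. By induction on the height in the forest, a stored slack is at most $(1+\Lambda^{-3})^{O(\log r')}\leq1+\Lambda^{-2}$ times the true one. Applying this to the two reference potentials of a cell gives~(\ref{eq:Stored}).

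\paragraph{Sketches for the next scale}
If $r'<r_L$, an instance at scale $r'$ needs sketches with parameters $\beta'=\Theta((r')^{1/50})$ and $\Lambda'\leq\Lambda$. Each of its blocks is a union of our blocks and lies in a single cell or small panel. For those in finite cells, we now prepare sketches of the stored lengths.

Consider one of our blocks inside such a large block. On it, the function $m$ of the large block equals the block's own function $m$ plus a row term and a column term given by the borders. For a rounded block, its own function is $\sigma N+R'$. All these terms are bounded by the mass of the large block. So we can express them in the new unit, with $O(1)$ units of error, and write their sum into the large sketch in $\Ot(\beta)$ time. Explicit entries are written one at a time. This adds $\Ot(n/\beta)$ time.

\subsection{Performing a refresh}
Given $x$, call a cell \emph{good} if it is finite and, under true lengths, not bad for $x$. This can be tested from its border. All true slacks in a good cell of mass $\mu$ are at least $\mu/\Lambda$. So by~(\ref{eq:Stored}), the stored lengths of a good cell already satisfy~(\ref{eq:Refresh}).

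We define $\ell'$ bottom-up. We maintain that it is consistent, satisfies~(\ref{eq:Refresh}), and is at most $\hat\ell$. In a leaf, let $\ell'=\ell$. In any other piece, let $\ell''$ be the lengths induced by the lengths $\ell'$ of the children. By induction, $\ell''$ has all three properties. Let $\ell'=\hat\ell$ on good cells and $\ell'=\ell''$ elsewhere. On the border of a good cell we have $\ell\leq\ell''\leq\hat\ell=\ell$. So the two definitions agree there, and $\ell'$ is consistent by Lemma~\ref{Lem:Modify}. The other two properties are immediate.

We only need to compute $\ell''$ on small panels and on bad or mixed cells. By Lemmas~\ref{Lem:Chain} and~\ref{Lem:Bad}, this takes $\Ot(S\kappa)$ products per panel. For pieces of size $r'$, we form the sketches of the recomputed entries one entry at a time and reuse the prepared sketches elsewhere. The total time is $\Ot(Sn/Q)=O(n/\lambda^6)$. This proves Lemma~\ref{Lem:Refresh}.

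\section{Computing Sketches}\label{sec:Sketch}
Here we prove Lemma~\ref{Lem:Sketch}. Fix an induced panel $A$. Let $d$ denote distances in $H=H_A$, which we view in the universal cover. For each block, we identify the part of $H$ it needs and search that part from all its rows at once.

\subsection{Leftmost shortest paths}
Order the arcs into a vertex from left to right, by the positions of their tails on the boundary of the child's universal cover. Order the arcs out of a vertex in the same way. Let $\inarc(i,v)$ be the first arc into $v$ that lies on a shortest path from row $i$ to $v$. Let $\outarc(v,j)$ be the first arc out of $v$ that lies on a shortest path from $v$ to column $j$.

\begin{Lem}\label{Lem:Rotate}
The arc $\inarc(i,v)$ is non-decreasing in $i$, and $\outarc(v,j)$ is non-decreasing in $j$. If $A(i,j)$ is finite, some shortest path from $i$ to $j$ enters each of its vertices $v$ by $\inarc(i,v)$ and leaves it by $\outarc(v,j)$.
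\end{Lem}
\begin{proof}
A path $P$ from a row to a column divides the universal cover into a left and a right side. Suppose a path $Z$ on the left side meets $P$. If the first meeting is at a vertex, then $Z$ enters it by an earlier arc than $P$ does. If instead an arc $(a,b)$ of $Z$ crosses an arc $(c,e)$ of $P$, the swap produces the arc $(a,e)$, which precedes $(c,e)$. In both cases, swapping gives a path that starts as $Z$, joins $P$ by an earlier arc, and continues along $P$.

Let $i'<i$. Take a shortest path from $i$ to $v$ ending with $\inarc(i,v)$, and extend it to a column to get $P$. Let $Z$ be a shortest path from $i'$ to $v$. By acyclicity, $Z$ first meets $P$ no later than $v$. Both swapped paths to $v$ are shortest paths, so $\inarc(i',v)\leq\inarc(i,v)$. The claim for $\outarc$ is symmetric.

Now obtain $P$ by following the arcs $\inarc(i,\cdot)$ back from $j$. If $P$ does not leave some $v$ by $\outarc(v,j)$, then a shortest path from $v$ to $j$ leaves $P$ to the left. Swapping where it next meets $P$ gives a shortest path from $i$ that joins $P$ by an earlier arc. This contradicts the choice of $P$.
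\end{proof}

\subsection{The vertices of a block}
Let $B=I\times J=[i_0,i_1]\times[j_0,j_1]$ be a finite block of mass $\mu>0$. For $j\in J$, let $\own(v,j)$ be the least $i\in I$ that minimizes $d(i,v)-A(i,j)$. We use the following observation repeatedly: adding a non-increasing function cannot decrease the least minimizer. In particular, $\own(v,j)$ is non-increasing in $j$.

The \emph{in-interval} of $v$ for $B$ consists of the arcs into $v$ from $\inarc(\own(v,j_1),v)$ to $\inarc(\own(v,j_0),v)$. The \emph{out-interval} is defined symmetrically, by reversing $H$ and transposing $A$.

We treat all blocks on one diagonal of the $\beta$-grid together. Choose offsets $o^0$ and $o^1$ for the rows of the diagonal such that, within each block, they equal $-\bar A(i,j_1)$ and $-\bar A(i,j_0)$ up to additive constants. Sweeps from these offsets give labels $y^0$ and $y^1$. By the tie rule, the corners $(i_0,j_0)$ and $(i_1,j_1)$ of $B$ are tight under both.

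Let $\delta=y^1-y^0$. On the rows, $\delta$ is non-increasing, and it drops by $\mu$ across $B$. Put
\[
V_B=\{v:\delta(i_1)\leq\delta(v)\leq\delta(i_0)\}.
\]
Since $\mu>0$, a vertex belongs to at most two such sets per diagonal.

\begin{Lem}\label{Lem:Strip}
If $v$ lies on a shortest path from $i\in I$ to $j\in J$, then both $y^0(v)$ and $y^1(v)$ are attained by rows of $I$. For any $v$ with this property, all paths from $I$ to $v$ that are tight under $y^0$ or $y^1$ lie in $V_B$.
\end{Lem}
\begin{proof}
Let $y$ be $y^0$ or $y^1$. Suppose a tight path $Z$ reaches $v$ from a row before $i_0$; rows after $i_1$ are symmetric. Let $W$ be a shortest path from $i_0$ to $j_0$. It is tight. If $Z$ meets $W$, swapping gives a tight path from $i_0$ to $v$.

Otherwise $v$ is strictly left of $W$, so both halves of the given path from $i$ to $j$ meet $W$. Swapping each half with $W$ gives
\begin{align*}
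d(i_0,v)+A(i,j_0)&\leq d(i,v)+A(i_0,j_0),\\
d(v,j_0)+A(i_0,j)&\leq d(v,j)+A(i_0,j_0).
\end{align*}
Adding these and using the Monge inequality, we get $d(i_0,v)+d(v,j_0)\leq A(i_0,j_0)$. So again there is a tight path from $i_0$ to $v$.

For the second claim, $\delta$ is non-increasing along paths tight under $y^0$ and non-decreasing along paths tight under $y^1$. As $v$ is reached from $I$ by paths of both kinds, $v\in V_B$. The same monotonicity then keeps every such path inside $V_B$.
\end{proof}

Repeat the two sweeps inside $V_B$, from the rows of $I$ only. Break ties by least row and then by first arc. Discard the vertices whose labels differ from $y^0$ or $y^1$. By Lemma~\ref{Lem:Strip}, we obtain the in-interval of every remaining vertex. Do the symmetric computation for out-intervals, and call a vertex \emph{active} for $B$ if it remains both times. All vertices on shortest paths from $I$ to $J$ are active.

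There are $\Ot(\sqrt\rho/\beta)$ diagonals, so these steps take $\Ot(\sqrt\rho/\beta)$ time per vertex of $H$.

\subsection{The arcs of a block}
For $(i,j)\in B$, let $E(i,j)=\mass([i_0,i]\times[j,j_1])$. This is the slack of the entry under $y^0$, and it lies in $[0,\mu]$. Since $m(i,j)=E(i,j_0)-E(i,j)$, it suffices to approximate $E$. From the border we know
\begin{align*}
F(i,i')&=\max\{0,\,E(i,j_0)-E(i',j_0)\},\\
F'(j',j)&=\max\{0,\,E(i_1,j)-E(i_1,j')\}.
\end{align*}
Additivity of mass gives $E(i,j)\leq F(i,i')+E(i',j)$ and $E(i',j)\leq E(i',j')+F'(j',j)$. Therefore
\begin{equation}\label{eq:Close}
E(i,j)=\min_{(i',j')\in B}\bigl(F(i,i')+E(i',j')+F'(j',j)\bigr).
\end{equation}
Call an arc \emph{useful} if both its ends are active, it lies in the in-interval of its head, and it lies in the out-interval of its tail.

\begin{Lem}\label{Lem:Useful}
The minimum in~(\ref{eq:Close}) is attained by a pair $(i',j')$ that is joined by a shortest path of useful arcs.
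\end{Lem}
\begin{proof}
Choose a minimizer with $i'+j'$ least, and take the path given by Lemma~\ref{Lem:Rotate}. Let $v$ be on this path, and put $\varphi(z)=d(z,v)-A(z,j_1)$ for $z\in I$. By our choice, $i'$ is the least minimizer of $\varphi+F(i,\cdot)$.

The least minimizers of $\varphi$ and of $\varphi-E(\cdot,j_0)$ are $\own(v,j_1)$ and $\own(v,j_0)$. Both $F(i,\cdot)$ and $-E(\cdot,j_0)-F(i,\cdot)$ are non-increasing. Hence $\own(v,j_1)\leq i'\leq\own(v,j_0)$. By Lemma~\ref{Lem:Rotate}, the arc $\inarc(i',v)$ is in the in-interval of $v$.

The argument for the out-interval is the same. It uses that $F'(\cdot,j)+E(i_1,\cdot)$ and $-F'(\cdot,j)$ are non-increasing.
\end{proof}

\subsection{Searching from all rows at once}
Assign each arc of $H$ that is not stored explicitly to one copy of a rounded block containing it. For the block $B$, each active vertex \emph{registers} as a column with every rounded block that meets its in-interval. It registers as a row with every rounded block that meets its out-interval.

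\begin{Lem}\label{Lem:Costs}
Let a rounded block have $h$ registered rows and columns. In $\Ot(h)$ time we can compute a packed matrix giving $\min\{\mu,\slack_{y^0}(u,v)\}$, for all registered $u$ and $v$, in units of $\theta$ with error $O(\theta)$. Here $\mu$ and $\theta$ are those of $B$.
\end{Lem}
\begin{proof}
By Lemma~\ref{Lem:Round}, the slack is the minimum of two non-negative expressions $f_u-(g_v+\sigma N(u,v))$. We treat each separately. The difficulty is that $\sigma$, $f_u$, and $g_v$ may be far larger than $\mu$.

Sort the numbers $f_u$ and $g_v$ modulo $\sigma$, and regard all their translates by multiples of $\sigma$ as marks on a line. Shorten to $\mu$ each gap between consecutive marks that is longer than $\mu$. This does not change any distance between marks once it is capped at $\mu$. It gives new values of $f_u$ and $g_v$, and a new period $\sigma=O(\beta\mu)$.

Now sort the new numbers $f_u$ and $g_v$ themselves. Shorten to $\sigma\Lambda^5+\mu$ each gap longer than that, and translate the least number to zero. If $f_u$ and $g_v$ are separated by such a gap, then $f_u>g_v$ by non-negativity, and their expression is at least $\mu$ both before and after. So the capped values are again unchanged.

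All numbers are now $O(\beta^2\Lambda^5\mu)$. Round $f_u$ and $g_v$ to multiples of $\theta$, and round $\sigma$ to a multiple of $\theta/\Lambda^5$. Each then has $O(\log\Lambda)$ bits, and we evaluate all expressions with $\Ot(1)$ packed operations.
\end{proof}

Process the active vertices in topological order. Each receives a packed vector with one field per row $i\in I$. The field holds the least slack of a path found from $i$, capped at $\mu$ and in units of $\theta$. A row starts with zero in its own field and $\mu$ in the others.

When the vector of $u$ is final, write it into a packed matrix for each rounded block in which $u$ is a registered row. To compute the vector of $v$, visit each rounded block in which $v$ is a registered column. Replicate column $v$ of the matrix from Lemma~\ref{Lem:Costs}, add the matrix of vectors, and take the minimum over the registered rows. This takes $\Ot(1)$ time per registration. Explicit arcs in the in-interval of $v$ are relaxed one at a time if their tails are active.

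This search relaxes every useful arc, and it relaxes only arcs of $H$. A path has $O(r')$ arcs, so the total rounding error is $O(r'\theta)$. Up to this error, the vectors of the columns in $J$ are upper bounds on $E$, and they equal $E$ at the pairs given by Lemma~\ref{Lem:Useful}. Substituting them into the right-hand side of~(\ref{eq:Close}) thus gives all of $E$ with error $O(r'\theta)$. This takes $\Ot(\beta)$ packed operations. As $\Lambda\geq(r')^2$, we have a sketch of $B$.

\paragraph{Running time}
Fix a vertex $v$ of $H$. It is active for $\Ot(\sqrt\rho/\beta)$ blocks. Order these by increasing rows and then by decreasing columns. In this order, the successive values $\own(v,j_1),\own(v,j_0)$ never decrease. By Lemma~\ref{Lem:Rotate}, the in-intervals of $v$ overlap only at their ends. The same holds for its out-intervals.

The arcs at $v$ belong to $\Ot(\sqrt\rho/\beta)$ blocks of children, and the arcs of each such block are consecutive. So $v$ registers $\Ot(\sqrt\rho/\beta)$ times in total. Each explicit arc is relaxed at most once, apart from the times when it is an end of an interval.

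We sum over all panels with Lemma~\ref{Lem:Local}. The $\Ot(\beta)$ time spent per block adds $\Ot(K\sqrt\rho/\beta)$, since $\beta^2\leq\sqrt\rho$. This proves Lemma~\ref{Lem:Sketch}.

\section{Divisions with Two Holes}\label{sec:Div}
It remains to prove Theorem~\ref{Thm:Div}. We first show how to split one graph and then how to repeat this in linear total time.

\subsection{One split}
We use a result of Lipton and Tarjan~\cite{LT}. Given a vertex-weighted planar graph with a rooted spanning tree, one can find in linear time two paths to the root whose removal leaves no component with more than $2/3$ of the weight.

\begin{Lem}\label{Lem:Split}
Let $H$ be the simple graph underlying a connected plane multigraph whose faces have length at most three. Let it have $m$ weighted vertices, at most two of which are marked. In $O(m)$ time we can remove $O(\sqrt m)$ vertices, including the marked ones, so that each remaining component $X$ has at most $2/3$ of the weight and $H-X$ has at most two components.
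\end{Lem}
\begin{proof}
Run a breadth-first search from a vertex $z$. Select every $\lceil\sqrt m\rceil$th positive level, with an offset such that the selected levels have at most $\sqrt m$ vertices in total. A \emph{region} is a component of the vertices beyond a selected level. Together with the root region $H-z$, the regions form a tree under inclusion.

The \emph{rim} of a region is the set of its outside neighbours. Rims are connected. For the root this is clear. Any other region is connected and has a connected complement, so the edges leaving it form a dual cycle. Consecutive edges of this cycle share a face of length at most three, so their outer ends are equal or adjacent.

Let $U^*$ be the lowest region with more than half the weight, or the root if there is none. In the search tree, contract the complement of $U^*$ to a root and each child of $U^*$ to a leaf. Find the two paths of Lipton and Tarjan in the contracted graph.

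The \emph{key} regions are the root, $U^*$, the lowest regions containing marked vertices, and all lowest common ancestors of these. The \emph{targets} of a key region $U$ are its children that contain key regions, and its marked vertices that lie in no child. For $U=U^*$, we add the lower ends of the two paths. Let $K_U$ consist of the rim of $U$, the rims of its target children, and a search tree path to the rim of $U$ from each of these rims and from each target vertex. This set is connected and has size $O(\sqrt m)$. We remove all the $O(1)$ sets $K_U$.

A remaining component $X$ lies outside $U^*$, or inside a child of $U^*$, or in a component left by the two paths. This gives the weight bound.

Let $U$ be the lowest key region containing $X$. If $X$ is in no target child of $U$, all neighbours of $X$ lie in $K_U$. If $X$ is in a target child, its neighbours lie in the rim of that child and the rim of the highest key region inside it, if there is one. So the neighbours of $X$ lie in at most two connected sets that avoid $X$. Every component of $H-X$ contains such a neighbour.
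\end{proof}

\subsection{All sizes in linear time}
Triangulate each face of the given graph $G$ in a zigzag pattern, allowing loops and parallel edges. The resulting graph $T$ has bounded degree. Put $g(\rho)=\sqrt\rho\log^8\rho$, and let $C$ be a large constant. We go through the sizes $\rho$ in decreasing order and maintain a growing vertex set $Z$. Each component $X$ of $T-Z$ will have at most $\rho$ vertices and at most $Cg(\rho)$ leaving edges, and $T-X$ will have at most two components.

To save time we work with contracted graphs, as in~\cite{Fre87,WN}. Compute Frederickson's multilevel partition~\cite{Fre97} of a spanning tree of $G$. In linear time, it gives nested partitions into connected clusters, where level $a$ has $O(1+(5/6)^an)$ clusters of at most $2^a$ vertices. The corresponding contractions of $T$, as simple graphs with edge multiplicities, take $O(n)$ time in total. For size $\rho$, we use the level $a=\lceil\log_{6/5}\log^2\rho\rceil$. It has $O(n/\log^2\rho)$ clusters of $O(\log^8\rho)$ vertices. The set $Z$ is always a union of clusters.

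To pass from $\rho$ to $\rho'=2\rho/3$, consider each component $X$ that violates a bound for $\rho'$. Contract its clusters, and contract each component of $T-X$ to a marked vertex of weight zero. Apply Lemma~\ref{Lem:Split} with clusters weighted by their numbers of vertices. Apply it again to each resulting component, with clusters weighted by their numbers of leaving edges. Add the removed clusters to $Z$. For all $X$ at once, the components of $T-X$ are found from the biconnected components of the cluster graph with each $X$ contracted. A step thus takes $O(n/\log^2\rho)$ time, which sums to $O(n)$ over all sizes.

We make the second application only to components that still have more than $Cg(\rho')$ leaving edges. There are $O(1)$ of these for each $X$. So $X$ contributes $O(g(\rho))$ vertices to $Z$, with a constant independent of $C$. After the second application, a component has at most $\frac23Cg(\rho)+O(g(\rho))$ leaving edges. For large $C$ and $\rho$ this is at most $Cg(\rho')$, since $g(\rho')\geq0.8g(\rho)$.

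The number of components that we split is $O(n/\rho+|Z|/(Cg(\rho)))$. Hence the new size of $Z$ is at most
\[
(1+O(1/C))|Z|+O(ng(\rho)/\rho).
\]
For large $\rho$, the ratio $g(\rho)/\rho$ grows by a factor of at least $1.2$ per step. So $|Z|=O(ng(\rho)/\rho)$ throughout.

The pieces of size $\rho$ are the components of $G-Z$ and the single vertices of $Z$. These partitions are nested and satisfy the bounds on vertices and boundary edges. The boundary edges of a piece inside $X$ end in $T-X$. Each of the at most two components of $T-X$ lies within one face of the piece, so the piece has at most two holes. Finally, the children and boundary orders of all pieces are assembled bottom-up in time linear in the total number of boundary edges, which is $O(n)$. This proves Theorem~\ref{Thm:Div}.

\section{Concluding Remarks}\label{sec:Concl}
We have shown that min $st$-cut and max $st$-flow in undirected planar graphs with word-size integer weights take linear time. Theorem~\ref{Thm:Pairs} also applies to the alignment grid of one string against two copies of another. It gives the cyclic edit distance of strings of lengths $m$ and $n$ in $O(mn)$ time for arbitrary non-negative word-size costs, where the algorithm of Maes~\cite{Maes} takes $O(mn\log m)$ time.

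Two questions remain. Can linear time be reached for real weights, using only additions and comparisons? And can it be reached for max $st$-flow in directed planar graphs, which Borradaile and Klein~\cite{BK} solve in $O(n\log n)$ time? We use that the input is undirected only in Section~\ref{sec:Reif}.

\end{document}
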